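\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{qn}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sullivan's theorem along a single orbit]{Sullivan's theorem along a single orbit of a quasiregular map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a no wandering domains theorem for quasiregular maps of the plane or the sphere, assuming neither expansion nor a global bound on the dilatation of the iterates. If the complex dilatation $\mu$ is of class $C^2$, then $\sum|\mu(z_n)|$ diverges along every bounded orbit $(z_n)$ that starts in a wandering domain. Thus Sullivan's theorem, and the recent theorem that entire functions have no wandering domains with bounded orbit, require the Cauchy--Riemann equations only at the points of one orbit. The regularity is sharp: for each $\alpha<1$ we construct a map of degree two with $\mu\in C^{1,\alpha}$ that acts by similarities on a bounded orbit of wandering discs.
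\end{abstract}

\maketitle

\section{Introduction}

Quasiregular mappings of the plane arise when the Cauchy--Riemann equations are relaxed to the Beltrami equation $f_{\bar z}=\mu_ff_z$, where the \emph{complex dilatation} $\mu_f$ satisfies $\|\mu_f\|_\infty<1$. Precise definitions are collected in Section~\ref{sec:def}. As in the analytic case, the \emph{Fatou set} $F(f)$ is the set where the iterates of $f$ are locally normal. Let $z_0\in F(f)$, put $z_n=f^n(z_0)$, and write $U_n$ for the component of $F(f)$ containing $z_n$. If the $U_n$ are all different, then they are called \emph{wandering domains}, and we call $(z_n)$ a \emph{wandering orbit}.

Sullivan~\cite{Sullivan} proved that rational functions have no wandering domains, and Rempe asked whether quasiregular analogues of polynomials can have them. Nicks~\cite{Nicks} showed that they can, and also found a quasiregular map with an essential singularity and a bounded orbit of wandering domains. For entire functions the latter behaviour is now known to be impossible. This was proved in 2026 by Prochorov, Rempe and Waterman~\cite{PRW}, by Drach, Pardo-Sim\'on and U\v{c}akar~\cite{DPU} and by Ye~\cite{Ye2}, following Ye's new proof of Sullivan's theorem by hyperbolic area~\cite{Ye}. The two sets of results leave a natural problem between them.

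\begin{qn}
How much analyticity does a quasiregular map need in order to rule out wandering domains?
\end{qn}

Both of Nicks' maps equal $z/2$ on the wandering domains, so analyticity there is not enough. Our main result is that the situation changes completely once $\mu_f$ has two derivatives. We write $C^{1,1}$ for the class of functions with locally Lipschitz first derivatives.

\begin{thm}\label{thm:main}
Let $G\subseteq\C$ be open, let $f:G\to\C$ be quasiregular, and let $(z_n)$ be a wandering orbit that lies in a compact subset of $G$. If $\mu_f$ is of class $C^2$, then
\[ \sum_{n=0}^\infty|\mu_f(z_n)|=\infty. \]
More generally, with no smoothness assumption on $f$, we have $\sum|u(z_n)|=\infty$ for every $C^{1,1}$ function $u:G\to\C$ such that $|\mu_f|\le|u|$ almost everywhere.
\end{thm}

The theorem applies to every wandering orbit of a quasiregular self-map of the sphere: choose coordinates with $\infty\in U_0\setminus\{z_0\}$ and restrict the map to $\C\setminus f^{-1}(\infty)$. Taking $u=0$ therefore gives both Sullivan's theorem and the theorem on bounded orbits of entire functions, neither of which is used in the proof. Away from the one orbit, however, $f$ may be very far from analytic. It may have saddle points and horseshoes, for example, and then it is not conjugate to any analytic function.

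The hypothesis can also be moved to the boundaries of the domains.

\begin{cor}\label{cor}
Let $f$ and $(z_n)$ be as in Theorem~\ref{thm:main}, with $\mu_f\in C^{1,1}$. Then $\mu_f$ does not vanish identically on $G\cap\bigcup\partial U_n$.

In particular, let $f=g\circ h$, where $g$ is rational and $h$ is a sense-preserving $C^3$ diffeomorphism of the sphere. If $\mu_f=0$ at every point outside $F(f)$, then $f$ has no wandering domains.
\end{cor}

As in Denjoy's theorem on circle diffeomorphisms, there is a critical degree of smoothness, and Theorem~\ref{thm:main} attains it.

\begin{thm}\label{thm:sharp}
Let $0<\alpha<1$ and $K>1$. There is a $K$-quasiregular map $p:\C\to\C$ of polynomial type and degree two, with $p\in C^{2,\alpha}$ and $\mu_p\in C^{1,\alpha}$, that has a bounded orbit of wandering domains $U_n$ such that each $U_n$ is a round disc on which $p$ is complex affine.
\end{thm}

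Two earlier results on non-analytic maps are close to ours. Norton and Sullivan~\cite{NS} showed that a $C^3$ torus diffeomorphism of Denjoy type cannot be conformal on its minimal set; see also~\cite{Navas}. The idea of comparing a $C^2$ dilatation with the areas of the wandering domains comes from their work, where it leads to a global bound on the dilatation of the iterates. No such bound is available here. Clark, de Faria and van Strien~\cite{CFS} excluded wandering domains for deep renormalisations of asymptotically holomorphic unimodal maps of bounded type, by estimating hyperbolic Jacobians to show that these maps are expanding.

The last step in the proof of Theorem~\ref{thm:main} is Ye's area argument. Two new ingredients make it applicable. The first, Lemma~\ref{lem:area}, controls how much hyperbolic area a quasiconformal map can destroy in a finitely punctured plane. Apart from a local term, the loss is bounded independently of the number and position of the punctures. The second replaces Montel's theorem and the density of repelling cycles, which are not available for our iterates. We puncture the plane along the wandering orbit itself, and show that the wandering domains must contain arbitrarily large hyperbolic neighbourhoods of the resulting cusps. Theorem~\ref{thm:sharp} is proved in the final section.

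\section{Definitions}\label{sec:def}

A continuous map $f:G\to\C$ is \emph{$K$-quasiregular} if it lies in $W^{1,2}_{\mathrm{loc}}(G)$ and $f_{\bar z}=\mu_ff_z$ almost everywhere, with $|\mu_f|\le(K-1)/(K+1)$. The least such $K$ is denoted by $K(f)$. Maps of the sphere $\Ch$ are treated in charts, and an injective quasiregular map is \emph{quasiconformal}. A quasiregular map of $\C$ is of \emph{polynomial type} if it tends to $\infty$ at $\infty$. We use without comment the measurable Riemann mapping theorem, the Stoilow factorisation into a quasiconformal map followed by an analytic one, and the compactness of bounded families of $K$-quasiregular maps~\cite{AIM,LV}.

The maps that we iterate are assumed to be nowhere locally constant, and so they are open. A point belongs to $F(f)$ if it has a neighbourhood on which all the iterates are defined and form a normal family for the spherical metric. Then $f(F(f))\subseteq F(f)$.

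We write $B(z,r)$ for Euclidean discs, $\D_t=B(0,t)$, $\D=\D_1$ and $\D^*=\D\setminus\{0\}$. Integrals with no stated measure are taken with respect to Euclidean area, and $|E|$ is the area of $E$. The letters $C$ and $c$ denote positive constants that may change from line to line.

Let $Z\subset\C$ be an open set that omits at least two points. Each component of $Z$ carries a hyperbolic metric $\rho_Z|dz|$ of curvature $-1$, and we denote the area measure by $A_Z$. Finitely punctured planes have finite area. For a finite set $E$, the Gauss--Bonnet theorem implies that
\begin{equation}\label{GB}
A_{Z\setminus E}-A_Z \ \text{ is a positive measure of mass at most } 2\pi\,\#E.
\end{equation}
If finite sets $E_N$ increase to a dense subset of $\C\setminus Z$, then $\rho_{\C\setminus E_N}$ increases to $\rho_Z$ on $Z$. Both facts are proved in \cite[\S2]{Ye}.

Suppose that $a$ is an isolated point of $\C\setminus Z$. The \emph{cusp cover} of $Z$ at $a$ is the covering by $\D^*$, of the component of $Z$ surrounding $a$, that corresponds to a small loop about $a$. It extends to an analytic map $\varphi:\D\to Z\cup\{a\}$ with $\varphi(0)=a$ and $\varphi'(0)\ne0$, and it is unique up to rotation. The set
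\[ \varphi(\{0<|\zeta|<e^{-2\pi}\}) \]
is the \emph{standard neighbourhood} of the cusp. By the collar theorem \cite[\S3.8]{Hubbard}, it is embedded and has area $1$, and the standard neighbourhoods of different cusps are disjoint.

Finally, let $\kappa$ be a $K$-quasiconformal map of $\D$ onto itself with $\kappa(0)=0$. The quasiconformal Schwarz lemma \cite[\S II.3]{LV} gives $|\kappa(\zeta)|\le4^{1-1/K}|\zeta|^{1/K}$. Astala's theorem \cite[Theorem~1.1]{Astala} gives $|\kappa(E)|\le M(K)|E|^{1/K}$ for Borel sets $E\subseteq\D$, where $M(K)=1+O(K-1)$ as $K\to1$. Applying these to $\kappa$ and $\kappa^{-1}$, we obtain an absolute constant $C$ such that
\begin{equation}\label{near1}
\bigl||\kappa(\zeta)|-|\zeta|\bigr|\le C(K-1),\qquad \bigl||\kappa(E)|-|E|\bigr|\le C(K-1).
\end{equation}

\section{Distortion estimates}

This section involves no dynamics.

\subsection{Self-maps of the disc}

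The first part of the next lemma is the classical estimate behind the Teichm\"uller--Wittich--Belinski\u{\i} theorem \cite[\S V.6]{LV}.

\begin{lem}\label{lem:disc}
Let $H$ be a $K$-quasiconformal map of $\D$ onto itself with $H(0)=0$.

\emph{(a)} If $H$ is conformal near $0$, then
\[ \bigl|\log|H'(0)|\bigr|\le C(K)\int_\D\frac{|\mu_H(\zeta)|}{|\zeta|^2}. \]

\emph{(b)} If $0<t<t'<1$ and $\eps=\|\mu_H\|_{L^1(\D)}+\|\mu_H\|_{L^\infty(\D_{t'})}$, then
\[ \bigl||H(\zeta)|-|\zeta|\bigr|\le C(K,t,t')\,\eps\quad\text{for }|\zeta|\le t. \]
\end{lem}

\begin{proof}
(a) Put $K_H=(1+|\mu_H|)/(1-|\mu_H|)$ and $I=\frac1{2\pi}\int_\D(K_H-1)|\zeta|^{-2}$. The annulus $\{e^{-L}<|\zeta|<1\}$ has modulus $L$. The length--area method, applied with the metric $|d\zeta|/|\zeta|$ to the joining and to the separating curves, shows that the modulus of its image lies between $L^2/(L+I)$ and $L+I$. This modulus is also $L-\log|H'(0)|+o(1)$ as $L\to\infty$. Hence $|\log|H'(0)||\le I$.

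(b) Write $H=\kappa\circ H_1$, where both factors are self-maps of $\D$ fixing $0$, and $\mu_{H_1}$ equals $0$ on $\D_{t'}$ and $\mu_H$ elsewhere. Then $K(\kappa)\le1+C\eps$, so by \eqref{near1} it is enough to treat $H_1$. Composing $H_1$ with automorphisms of $\D$ and using (a), we see that its hyperbolic derivative lies between $e^{-C\eps}$ and $e^{C\eps}$ on $\overline{\D_t}$. For $|\zeta|\le t$, the hyperbolic distance $d$ therefore satisfies
\[ e^{-C\eps}d(0,\zeta)\le d(0,H_1(\zeta))\le e^{C\eps}d(0,\zeta). \]
For the first inequality, follow the pre-image of $[0,H_1(\zeta)]$ until it first reaches the circle of radius $|\zeta|$.
\end{proof}

\subsection{Majorants for the dilatation}

We call $m:\C\to[0,\infty)$ \emph{admissible} if it is a finite sum of functions $|v|$, where each $v$ is real, of class $C^{1,1}$ and constant near infinity. If $M$ is a Lipschitz constant for $\nabla v$, then $|v|+M|z|^2$ is the maximum of two convex functions and so is convex. Thus the distributional Laplacian $\Delta m$ is a compactly supported signed measure, bounded below by a constant multiple of area. Let $\sigma$ be its positive part, which is a finite measure.

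For a locally injective analytic map $\psi:\D\to\C$, define
\[ \cN(\psi)=\int_\C\ \sum_{\psi(\zeta)=x}\log^2|\zeta|\ d\sigma(x). \]
Since $\Delta(m\circ\psi)$ is the pull-back of $\Delta m$, Jensen's formula gives
\[ \int_0^{2\pi}m(\psi(re^{i\theta}))\,d\theta\le2\pi m(\psi(0))+\int_\C\ \sum_{\psi(\zeta)=x}\log^+\frac r{|\zeta|}\ d\sigma(x). \]
Integrating against $r\,dr$ and $dr/r$, we find that, for $0<\tau<1$,
\begin{align}
\int_\D m\circ\psi&\le\pi m(\psi(0))+\cN(\psi),\label{J1}\\
\int_{\D\setminus\D_\tau}\frac{m(\psi(\zeta))}{|\zeta|^2}&\le2\pi m(\psi(0))\log\frac1\tau+\cN(\psi).\label{J2}
\end{align}

Summability of $m$ along a sequence spreads to the scale of the gaps in the sequence.

\begin{lem}\label{lem:sum}
Let $m$ be admissible. Suppose that the discs $B(z_n,s_n/2)$ are disjoint and lie in a bounded set, and that $\sum m(z_n)<\infty$. Then, for every $L\ge1$,
\[ \sum_n\sup_{B(z_n,Ls_n)}m<\infty\quad\text{and}\quad\sum_n\int_\C\Bigl(\log^+\frac{Ls_n}{|x-z_n|}\Bigr)^2d\sigma(x)<\infty. \]
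\end{lem}

\begin{proof}
We may assume that $m=|v|$. Let $a(r)$ be the mean of the convex function $|v|+M|z-z_n|^2$ over $\partial B(z_n,r)$. The Laplacian $\nu$ of this function is a positive Radon measure that does not depend on $n$, and $\sigma\le\nu$. Taylor's theorem and the convexity of $a$ give
\[ \frac{2r}\pi|\nabla v(z_n)|-|v(z_n)|\le a(r)\le a(0)+ra'(r-)=|v(z_n)|+\frac{\nu(B(z_n,r))}{2\pi}. \]
Taking $r=s_n/2$ and using disjointness, we see that the numbers
\[ e_n=|v(z_n)|+s_n|\nabla v(z_n)|+s_n^2 \]
have a finite sum. On $B(z_n,Ls_n)$ we have $|v|\le Ce_n$ and $|\nabla v|\le Ce_n/s_n$. The first bound proves the first assertion. The second gives
\[ \sigma(B(z_n,r))\le2\pi ra'(r-)\le Ce_nr/s_n\quad\text{for } r\le Ls_n, \]
so that the $n$th integral is at most $Ce_n$.
\end{proof}

\subsection{Loss of hyperbolic area}

The point of the next lemma is that the constants do not depend on $X$, and that $m$ need not be small at the punctures.

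\begin{lem}\label{lem:area}
Let $h:\C\to\C$ be $K$-quasiconformal with $|\mu_h|\le m$, where $m$ is admissible. There is a constant $C_0=C_0(K,m)$ with the following property. For every finitely punctured plane $X$ with at least two punctures, there is a function $\ell_X\ge0$ with $\int_X\ell_X\,dA_X\le C_0$ such that
\[ A_X(Q)\le A_{h(X)}(h(Q))+\int_Q\ell_X\,dA_X+C(K,L)\sup_Dm \]
whenever $D\subset X$ is a simply connected domain and $Q\subset D$ is a compact set of diameter at most $L$ in the hyperbolic metric of $D$.
\end{lem}

\begin{proof}
For $w\in X$, let $\psi_w:\D\to X$ be a universal covering with $\psi_w(0)=w$. The sum $\sum_{\psi_w(\zeta)=x}\log^2|\zeta|$ depends only on the lengths of the geodesics from $w$ to $x$, and so it is symmetric in $w$ and $x$. Unfolding the integral over $w$ to the universal cover gives
\begin{equation}\label{unfold}
\int_X\cN(\psi_w)\,dA_X(w)=\sigma(X)\int_\D\frac{4\log^2|\zeta|}{(1-|\zeta|^2)^2}\le C\sigma(\C).
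\end{equation}

Put $\eps=\sup_Dm$ and factorise $h=\kappa\circ h_1$ into quasiconformal maps of $\C$, where $\mu_{h_1}$ equals $0$ on $D$ and $\mu_h$ elsewhere. Then $K(\kappa)\le1+C\eps$.

For $w\in Q$, lift $h_1:X\to h_1(X)$ by means of $\psi_w$ to a self-map $H$ of $\D$ fixing $0$. We have $|\mu_H|\le m\circ\psi_w$. By Koebe's theorem, the lift of $D$ through $0$ contains $\D_\tau$, where $\tau=\tau(w)=\rho_X(w)/(4\rho_D(w))\le\frac14$. So $H$ is conformal on $\D_\tau$. The hyperbolic Jacobian of $h_1$ at $w$ is $J(w)=|H'(0)|^2$, and Lemma~\ref{lem:disc}(a) and \eqref{J2} give
\[ 1-J(w)\le-\log J(w)\le C_1m(w)\log\frac1\tau+C_1\cN(\psi_w), \]
with $C_1=C_1(K)$. Define $\ell_X(w)=C_1\cN(\psi_w)$, so that \eqref{unfold} provides $C_0$. Now $dA_X=16\tau^2dA_D$, the function $\tau^2\log(1/\tau)$ is bounded, and $A_D(Q)\le C(L)$. Integration over $Q$ therefore yields
\[ A_X(Q)\le A_{h_1(X)}(h_1(Q))+\int_Q\ell_X\,dA_X+C\eps. \]

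It remains to show that $\kappa$ reduces the area of $h_1(Q)$ by at most $C\eps$. Since $h_1$ is conformal on $D$, the set $h_1(Q)$ lifts injectively to a set $\widetilde Q$ in the universal cover of $h_1(X)$, with $0\in\widetilde Q\subseteq\overline{\D_t}$ and $t=\tanh(L/2)$. Let $\tilde\kappa$ be a lift of $\kappa$ fixing $0$. The function $\varrho(r)=4(1-\min\{r,t\}^2)^{-2}$ is bounded and Lipschitz, so
\[ A_\D(\tilde\kappa(\widetilde Q))\ge\int_{\tilde\kappa(\widetilde Q)}\varrho(|\zeta|)\ge\int_{\tilde\kappa(\widetilde Q)}\varrho(|\tilde\kappa^{-1}(\zeta)|)-C\eps\ge\int_{\widetilde Q}\varrho(|\zeta|)-C\eps. \]
Here we used the first part of \eqref{near1}, and then the second part on each superlevel set of $\varrho(|\zeta|)$ in $\widetilde Q$. The left-hand side is $A_{h(X)}(h(Q))$ and the last integral is $A_{h_1(X)}(h_1(Q))$.
\end{proof}

\section{The main argument}

Let $f$, $u$ and $(z_n)$ be as in Theorem~\ref{thm:main}, and suppose for a contradiction that $\sum|u(z_n)|<\infty$. The closure $P$ of the orbit is a compact subset of $G$, and $f(P)\subseteq P$. As $U_n\cap P=\{z_n\}$, the numbers
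\[ s_n=\dist(z_n,P\setminus\{z_n\}) \]
are positive. The discs $B(z_n,s_n/2)$ are disjoint, and so $s_n\to0$.

\subsection{Preparing the map and the domains}

We first extend $f$ from a neighbourhood of $P$ to the sphere. Write $f=g\circ h_0$, with $h_0:\C\to\C$ quasiconformal and $g$ analytic on $h_0(G)$. Choose a smooth function $0\le\chi\le1$ that has compact support in $h_0(G)$, equals $1$ near $h_0(P)$, and is such that $g'\ne0$ on the closure of $\{0<\chi<1\}$. By Runge's theorem there is a rational function $g_1$ as close as we like to $g$ near the support of $\chi$. Adding a small multiple of $z$ if necessary, we may assume that $g_1(\infty)=\infty$. Then $(\chi g+(1-\chi)g_1)\circ h_0$ is a quasiregular self-map of $\Ch$. For some $\eps_0>0$, it agrees with $f$ on the closed $\eps_0$-neighbourhood of $P$.

From now on $f$ denotes this new map, while $U_n$ keeps its original meaning. We have
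\[ f=R\circ h, \]
where $h:\C\to\C$ is $K$-quasiconformal and $R$ is rational with $R(\infty)=\infty$. Let $S$ be the set of finite critical values of $R$. If $\chi_1$ is a smooth cut-off function that equals $1$ on $P$ and is supported within $\eps_0$ of $P$, then
\[ m=|\chi_1\Real u|+|\chi_1\Imag u|+|1-\chi_1| \]
is admissible, $|\mu_h|\le m$ and $\sum m(z_n)<\infty$. Thus Lemma~\ref{lem:sum} applies.

For a bounded domain $W$, let $\widehat W$ be the simply connected domain obtained by adding to $W$ the bounded components of its complement. Since $f$ is open, the maximum principle gives $f(\widehat W)\subseteq\widehat{f(W)}$ whenever $W\subseteq B(z_n,\eps_0)$.

\begin{lem}\label{lem:V}
There are disjoint bounded domains $V_n\ni z_n$ such that $f(V_n)\subseteq V_{n+1}$ and the following hold.

\emph{(a)} If $W\ni z_n$ is a domain and $f^k(W)\subseteq B(z_{n+k},\delta_k)$ for all $k\ge0$, where $\delta_k\le\eps_0$ and $\delta_k\to0$, then $\widehat W\subseteq V_n$.

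\emph{(b)} For all large $n$, the set $\overline{B(z_n,3s_n)}\setminus V_n$ contains a continuum of diameter at least $s_n$.
\end{lem}

\begin{proof}
Let $V_n$ be the union of all domains $W$ such that $z_n\in W\subseteq U_n$ and $f^k(W)\subseteq B(z_{n+k},\eps_0)$ for all $k\ge0$. Such domains exist by equicontinuity. The $V_n$ are disjoint and $f(V_n)\subseteq V_{n+1}$. In (a) we have $f^k(\widehat W)\subseteq B(z_{n+k},\delta_k)$, so the iterates are normal on $\widehat W$ and hence $\widehat W\subseteq V_n$.

For (b), choose $l\ne n$ with $|z_l-z_n|<2s_n$. It is enough to join $z_l$ to $\partial B(z_l,s_n)$ by a continuum in $\overline{B(z_l,s_n)}\setminus V_n$. Put $d_i=\diam V_i$. If $\inf d_i>0$, then for large $n$ an arc in $V_l$ will do. If $\inf d_i=0$, then we claim that $z_l\notin\widehat V_n$, so that a subcontinuum of $\Ch\setminus\widehat V_n$ will do.

Suppose instead that $z_l\in\widehat V_n$. Then $z_{l+k}\in\widehat V_{n+k}$ for all $k\ge0$. By disjointness $V_{l+k}\subset\widehat V_{n+k}$, and so $d_{l+k}\le d_{n+k}$. If $l<n$, this contradicts $\inf d_i=0$. If $l>n$, it shows that $d_i\to0$ along some residue class modulo $l-n$. By uniform continuity of $f$, it follows that $\diam f^k(V_n)\to0$. Now (a) gives $z_l\in\widehat V_n\subseteq V_n$, which is false.
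\end{proof}

Note that disjointness forces $V_n\cap P=\{z_n\}$, and $V_n\cap S=\emptyset$ for large $n$.

\subsection{Two sequences of coverings}

Put $X=\C\setminus P$. Let $\varphi_n$ be the cusp cover of $X$ at $z_n$, and let $\psi_n:\D\to V_n$ be a universal covering with $\psi_n(0)=z_n$. We shall use the $\psi_n$ to follow the dynamics forwards and the $\varphi_n$ to follow it backwards.

For $0<t<1$ and large $n$, we have
\begin{gather}
B(z_n,ts_n)\subseteq\varphi_n(\D_t),\label{lower}\\
|\varphi_n(\zeta)-z_n|+|\psi_n(\zeta)-z_n|\le C(t)s_n|\zeta|\quad\text{for }|\zeta|\le t.\label{upper}
\end{gather}
Indeed, \eqref{lower} is the Schwarz lemma for $\varphi_n^{-1}$ on $B(z_n,s_n)$. If $a\in P$ and $|a-z_n|=s_n$, then $(\varphi_n-z_n)/(a-z_n)$ is subordinate to the cusp cover of $\C\setminus\{0,1\}$ at $0$, which gives the bound for $\varphi_n$. The bound for $\psi_n$ follows from Lemma~\ref{lem:V}(b), Schottky's theorem and the Schwarz lemma.

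\begin{lem}\label{lem:covers}
Let $0<t<1$, and let $H_n$ be $K$-quasiconformal maps of $\D$ onto itself fixing $0$. Suppose either that $|\mu_{H_n}|\le m\circ\varphi_n$ for all $n$, or that $|\mu_{H_n}|\le m\circ\psi_n$ for all $n$. Then
\[ \sum_n\Bigl(\,\sup_{|\zeta|\le t}\bigl||H_n(\zeta)|-|\zeta|\bigr|+\|\mu_{H_n}\|_{L^\infty(\D_t)}\Bigr)<\infty. \]
\end{lem}

\begin{proof}
By \eqref{upper} and Lemma~\ref{lem:sum}, the norms $\|\mu_{H_n}\|_{L^\infty(\D_{t'})}$ are summable for each $t'<1$. In view of Lemma~\ref{lem:disc}(b) and \eqref{J1}, it remains to show that $\cN(\varphi_n)$ and $\cN(\psi_n)$ are summable over large $n$.

Fix $x\in X$, and cover its component by $\D$ so that $0$ lies over $x$. The pairs $(n,\zeta)$ with $\varphi_n(\zeta)=x$ correspond bijectively to the horodiscs that lie over the standard neighbourhoods of the cusps $z_n$ of this component. Put $y=\log(1/|\zeta|)$. The horodisc corresponding to $(n,\zeta)$ is at signed hyperbolic distance $\log(2\pi/y)$ from $0$, so its Euclidean radius is $y/(y+2\pi)$. The horodiscs are disjoint, and thus the squares of their radii sum to at most $1$. Hence the pairs with $y\le2\pi$ contribute at most $16\pi^2$ to $\sum y^2$. At most one pair has $y>2\pi$, and \eqref{upper} applies to it. Therefore
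\[ \sum_n\ \sum_{\varphi_n(\zeta)=x}\log^2|\zeta|\le16\pi^2+\sum_n\Bigl(\log^+\frac{Cs_n}{|x-z_n|}\Bigr)^2. \]
Integrating against $\sigma$ and using Lemma~\ref{lem:sum}, we obtain $\sum\cN(\varphi_n)<\infty$.

Next, $\mathcal G_n(x)=\sum_{\psi_n(\zeta)=x}\log(1/|\zeta|)$ is the Green function of $V_n$ with pole at $z_n$. Let $\Gamma$ be the continuum in Lemma~\ref{lem:V}(b), and take $a,b\in\Gamma$ with $|a-b|\ge s_n$. The map $T(x)=(x-z_n)/(x-a)$ sends $\Gamma$ to a continuum that contains $\infty$ and meets $\overline{\D_3}$. So $T(V_n)$ lies in a simply connected domain whose conformal radius at $0$ is at most $12$. Since $|T(x)|\ge|x-z_n|/(|x-z_n|+3s_n)$, Koebe's growth theorem gives
\[ \mathcal G_n(x)\le C+\log^+\frac{s_n}{|x-z_n|}\quad\text{for }x\in V_n. \]
Now $\cN(\psi_n)\le\int_{V_n}\mathcal G_n^2\,d\sigma$. These integrals are summable by Lemma~\ref{lem:sum}, because the $V_n$ are disjoint and $\sigma$ is finite.
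\end{proof}

\begin{lem}\label{lem:forward}
For all large $j$, there is a neighbourhood $W$ of $z_j$ such that $f^{n-j}(W)\subseteq B(z_n,s_n/4)$ for every $n\ge j$.
\end{lem}

\begin{proof}
Lift $h:V_n\to h(V_n)$ and $R:h(V_n)\to V_{n+1}$ to maps of the universal covers that fix $0$. Lemma~\ref{lem:covers} applies to the first lift and the Schwarz lemma to the second. Hence there is a summable sequence $\beta_n\ge0$ such that $f(\psi_n(\D_r))\subseteq\psi_{n+1}(\D_{r+\beta_n})$ for $r\le\frac12$ and large $n$. By \eqref{upper}, we can take $W=\psi_j(\D_r)$, with $r$ small and $j$ so large that $\sum_{n\ge j}\beta_n<r$.
\end{proof}

\begin{lem}\label{lem:backward}
Let $0<t<1$. For all large $n$, there is a quasiregular map $F_n:\D_t\to\D$ with $F_n(0)=0$ such that
\[ f\circ\varphi_n\circ F_n=\varphi_{n+1},\qquad|F_n(\zeta)|\le|\zeta|+\beta_n,\qquad K(F_n)\le1+\beta_n, \]
where $\sum\beta_n<\infty$.
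\end{lem}

\begin{proof}
Let $Y=X\setminus S$, and let $\varphi_n^Y$ be the cusp cover of $Y$ at $z_n$. The inclusion of $Y$ in $X$ lifts to an analytic map $I_n:\D\to\D$ with $I_n(0)=0$ and $\varphi_n\circ I_n=\varphi_n^Y$. After rotating $\varphi_n^Y$, we have $I_n'(0)=1-\eta_n$ with $0\le\eta_n<1$.

The Schwarz--Pick lemma for $I_n(\zeta)/\zeta$ gives $|I_n(\zeta)|\le(1-\eta_n/2)|\zeta|$ when $|\zeta|\le e^{-2\pi}$. So the standard neighbourhood of $z_n$ in $Y$, which has area $1$ in $Y$, has area at most $2\pi/(2\pi+\eta_n/2)$ in $X$. These neighbourhoods are disjoint, and hence $\sum\eta_n<\infty$ by \eqref{GB}. Moreover, $1-I_n(\zeta)/\zeta$ has non-negative real part, so that $|I_n(\zeta)-\zeta|\le2\eta_n/(1-|\zeta|)$. By Rouch\'e's theorem, for large $n$ there is an inverse branch $I_n^{-1}$ on $\D_t$ that fixes $0$ and satisfies $|I_n^{-1}(\zeta)|\le|\zeta|+C\eta_n$.

Let $\varphi_n^h$ be the cusp cover of $h(X)$ at $h(z_n)$. The map $R:R^{-1}(Y)\to Y$ is a covering, and $R^{-1}(Y)\subseteq h(X)$ because $P\cup\{\infty\}$ is forward invariant under $f$. For large $n$ we have $z_{n+1}\notin S$, so the equation
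\[ R\circ\varphi_n^h\circ R_n=\varphi_{n+1}^Y,\qquad R_n(0)=0, \]
defines an analytic germ $R_n$. As the fundamental group of $\D^*$ is generated by a small loop, the lifting criterion extends $R_n$ to an analytic self-map of $\D$. Thus $|R_n(\zeta)|\le|\zeta|$.

Finally, $h$ lifts to a $K$-quasiconformal map $H_n$ of $\D$ onto itself with $H_n(0)=0$ and $\varphi_n^h\circ H_n=h\circ\varphi_n$. Apply Lemma~\ref{lem:covers} with some radius $t'\in(t,1)$. For large $n$, the set $H_n(\D_{t'})$ contains $R_n(I_{n+1}^{-1}(\D_t))$, and
\[ F_n=H_n^{-1}\circ R_n\circ I_{n+1}^{-1} \]
has the required properties.
\end{proof}

Together, the last two lemmas show that large cusp neighbourhoods follow the orbit.

\begin{lem}\label{lem:large}
For each $t\in(\frac12,1)$, there exist $L\ge1$ and arbitrarily large $j$ such that
\[ f^{n-j}(\varphi_j(\D_t))\subseteq B(z_n,Ls_n)\quad\text{for all }n\ge j. \]
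\end{lem}

\begin{proof}
Take $t<t_1<t_2<t_3<1$ and apply Lemma~\ref{lem:backward} on $\D_{t_3}$. Put $b_j=\sum_{n\ge j}\beta_n$. If $j_0$ is large and $n>j\ge j_0$, then $F_{j,n}=F_j\circ\dots\circ F_{n-1}$ is defined on $\D_{t_2}$, takes values in $\D_{t_3}$, and satisfies
\[ f^{n-j}\circ\varphi_j\circ F_{j,n}=\varphi_n,\qquad|F_{j,n}(\zeta)|\le|\zeta|+b_j,\qquad K(F_{j,n})\le e^{b_j}. \]
Choose an increasing sequence $(n_k)$ such that $F_{j_0,n_k}\to\Phi$ locally uniformly on $\D_{t_2}$. Then $\Phi(0)=0$, but $\Phi\not\equiv0$. Indeed, otherwise $\varphi_{j_0}(F_{j_0,n_k}(\D_{1/2}))$ would eventually lie in the neighbourhood of $z_{j_0}$ given by Lemma~\ref{lem:forward}. We would then have $\varphi_{n_k}(\D_{1/2})\subseteq B(z_{n_k},s_{n_k}/4)$, contrary to \eqref{lower}.

Let $\Psi$ be any limit of maps $F_{n_k,n_l}$ with $l>k\to\infty$. Then $\Psi$ is analytic on $\D_{t_2}$, with $|\Psi(\zeta)|\le|\zeta|$ and $\Phi=\Phi\circ\Psi$. If $\Psi$ were not a rotation, its iterates would tend to $0$ and $\Phi$ would vanish identically. So every such limit is a rotation. By compactness and a winding number argument,
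\[ \D_t\subseteq F_{n_k,n_l}(\D_{t_1})\quad\text{for all large $k$ and all }l>k. \]
Let $j=n_k$ for such a $k$. Given $n\ge j$, choose $n_l>n$. Then
\[ f^{n-j}(\varphi_j(\D_t))\subseteq\varphi_n(F_{n,n_l}(\D_{t_1}))\subseteq\varphi_n(\D_{t_3}), \]
and the result follows from \eqref{upper}.
\end{proof}

\subsection{Counting area}

We now complete the proof of Theorem~\ref{thm:main}, following the telescoping argument of Ye~\cite{Ye}. With $C_0$ from Lemma~\ref{lem:area}, put
\[ C_*=C_0+2\pi(\#S+1)+1. \]
A half-disc has infinite area in $\D^*$. We can therefore choose a simply connected domain $D_*$ with compact closure in $\D^*$, and a compact set $Q_*\subset D_*$, such that
\begin{equation}\label{big}
A_{\D^*}(Q_*)>C_*.
\end{equation}
Take $t\in(\frac12,1)$ with $D_*\subset\D_t$, and let $L$ and $j$ be as in Lemma~\ref{lem:large}. In what follows $j$ is taken sufficiently large, while $D_*$, $Q_*$ and $L$ stay fixed. For $n\ge j$, let $W_n$, $D_n$ and $Q_n$ be the images of $\D_t$, $D_*$ and $Q_*$ under $f^{n-j}\circ\varphi_j$.

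By Lemma~\ref{lem:V}(a), we have $\widehat W_n\subseteq V_n$. The simply connected domain $\widehat W_j$ meets $P$ only at $z_j$, so the branch of $\varphi_j^{-1}$ at $z_j$ extends to it. Hence $\varphi_j$ is injective on $\D_t$, and
\begin{equation}\label{same}
A_X(Q_j)=A_{\D^*}(Q_*).
\end{equation}
Similarly, $\widehat W_{n+1}$ does not meet $S$, and so $f$ is injective on $W_n$. Since $W_n\subseteq B(z_n,Ls_n)$, Lemma~\ref{lem:sum} shows that
\begin{equation}\label{tail}
\sum_{n\ge j}\sup_{W_n}m\to0\quad\text{as }j\to\infty.
\end{equation}
In particular, each $f^{n-j}\circ\varphi_j$ is $2$-quasiconformal on $\D_t$. Thus $D_n$ is a simply connected subdomain of $V_n\setminus\{z_n\}$, and the hyperbolic diameter of $Q_n$ in $D_n$ is bounded in terms of $D_*$ and $Q_*$ alone.

For $N\ge1$, put $X_N=\C\setminus\{z_0,\dots,z_N\}$ and $Y_N=X_{N+1}\setminus S$. The map $R$ is a covering from $R^{-1}(Y_N)\subseteq h(X_N)$ onto $Y_N$, and it is injective on $h(Q_n)$. The Schwarz--Pick lemma gives $A_{h(X_N)}(h(Q_n))\le A_{Y_N}(Q_{n+1})$. Combining this with Lemma~\ref{lem:area}, we obtain
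\[ A_{X_N}(Q_n)-A_{X_N}(Q_{n+1})\le(A_{Y_N}-A_{X_N})(Q_{n+1})+\int_{Q_n}\ell_{X_N}\,dA_{X_N}+C\sup_{W_n}m, \]
where $C$ is independent of $j$, $n$ and $N$. The $Q_n$ are disjoint and $X_N$ has finite area, so $A_{X_N}(Q_n)\to0$ as $n\to\infty$. Summing over $n\ge j$ and using \eqref{GB} and \eqref{tail} now gives
\[ A_{X_N}(Q_j)\le2\pi(\#S+1)+C_0+C\sum_{n\ge j}\sup_{W_n}m\le C_*. \]
Letting $N\to\infty$, we find that $A_X(Q_j)\le C_*$. This contradicts \eqref{big} and \eqref{same}, and proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $\mu_f=0$ on $G\cap\bigcup\partial U_n$. Let $v$ be the real or the imaginary part of $\chi\mu_f$, where $\chi$ is smooth, has compact support in $G$, and equals $1$ on the orbit. Let $M>0$ be a Lipschitz constant for $\nabla v$, and put $M_n=\sup_{U_n}|v|$. If $M_n>0$, then it is attained at a point of $U_n$, and $\nabla v=0$ there. The disc of radius $\sqrt{M_n/M}$ about this point contains no zero of $v$, so it lies in $U_n$ and in the support of $v$. These discs are disjoint, and hence $\sum M_n<\infty$. Thus $\sum|\mu_f(z_n)|<\infty$, contrary to Theorem~\ref{thm:main}.

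For the second statement, note that $\mu_f=\mu_h$ is of class $C^2$. Given a wandering domain $U_0$, choose coordinates with $\infty\in U_0\setminus\{z_0\}$. The domains $U_n$ with $n\ge1$ then lie in a bounded set, and the same argument applies.
\end{proof}

\begin{rem}
For a map $p$ of polynomial type with $\deg p>K(p)$, Nicks~\cite{Nicks} also considered wandering components of $\C\setminus\overline{I(p)}$, where $I(p)$ is the escaping set. Theorem~\ref{thm:main} holds for these too. Indeed, $I(p)$ is open, connected and contains a neighbourhood of infinity~\cite{FN}, so the components in question lie in a bounded set and are simply connected. They can therefore serve as the domains $V_n$ of Lemma~\ref{lem:V}, and the proof uses nothing else about the Fatou set.
\end{rem}

\section{A map of class $C^{2,\alpha}$ with conformal wandering}

We now prove Theorem~\ref{thm:sharp}. The idea is that an orbit which spirals slowly out of a neutral fixed point can take about $n$ steps at mutual distances almost as large as $n^{-1/2}$. This leaves enough room to contract a neighbourhood of the orbit by perturbations that are small in $C^{2,\alpha}$.

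Fix an even integer $b>0$ such that
\begin{equation}\label{b}
(1+\alpha)\Bigl(\frac12+\frac2b\Bigr)<1.
\end{equation}
Let $\eta>0$ be small, and put $\Lambda=10/\eta$, $\omega=e^{2\pi i\sqrt2}$ and $\lambda=\Lambda\omega$. Then $|\omega^q-1|\ge c/q$ for all integers $q\ge1$. Let $\chi$ be a smooth function that equals $1$ on $[0,1]$, decreases strictly on $[1,2]$, and vanishes on $[2,\infty)$.

\subsection{A spiralling orbit}

The map
\[ z\mapsto\lambda\Bigl(z(1-z)+\chi(|z|/\eta)\,z^2+\chi(|1-z|/\eta)\,(1-z)^2\Bigr) \]
is quasiregular of degree two, with dilatation $1+O(\eta)$. It equals $\lambda z$ on $B(0,\eta)$ and $\lambda(1-z)$ on $B(1,\eta)$. We obtain $p_0$ by redefining it on $B(0,\eta)$ as
\[ p_0(z)=\omega z\exp\gamma(\log|z|). \]
Here $\gamma$ is smooth with $0\le\gamma'\le\eta$, while $\gamma(x)=\log\Lambda$ for $x\ge\log(\eta/2)$ and $\gamma(x)=e^{bx}$ near $-\infty$. Thus $p_0(z)=\omega z\exp(|z|^b)$ near $0$. The map $p_0$ is smooth, and its dilatation is still $1+O(\eta)$.

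Let $a_0=1$, and for $n\ge1$ let $a_n$ be the pre-image of $a_{n-1}$ in $B(0,\eta/2)$. Then $a_n=\omega^{-n}|a_n|$, the moduli $|a_n|$ decrease strictly to $0$, and $|a_n|^{-b}-|a_{n-1}|^{-b}\to b$. Hence
\[ |a_n|\sim(bn)^{-1/b}\quad\text{and}\quad\log|a_{n-1}/a_n|\ge c/n. \]
Comparing moduli and arguments, we find that, for $n\ge0$ and $q\ge1$,
\[ \frac{|a_n-a_{n+q}|}{|a_n|}\ge c\max\Bigl\{\min\Bigl\{1,\frac q{n+1}\Bigr\},\frac1q\Bigr\}\ge\frac c{\sqrt{n+1}}. \]
Put $r_n=c_1|a_n|(n+n_0)^{-1/2}$, with $c_1$ small and $n_0$ large. The discs $B(a_n,2r_n)$ are then disjoint. The first lies in $B(1,\eta)$ and the others lie in $B(0,\eta)$.

We use the charts $\Xi_n(\xi)=a_n+\omega^{-n}r_n\xi$. For $n\ge1$, the map $p_0$ is represented on $\D_2$ by $g_n=\Xi_{n-1}^{-1}\circ p_0\circ\Xi_n$, which fixes $0$ and has
\[ Dg_n(0)=\Bigl(1-\frac1{n+n_0}\Bigr)^{1/2}\begin{pmatrix}1+\gamma'(\log|a_n|)&0\\0&1\end{pmatrix}. \]
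Its derivatives of orders $i=2,3$ are bounded by
\[ Cr_n^{i-1}|a_n|^{b+1-i}\le Cn^{-1}(n+n_0)^{-1/2}, \]
with $C$ independent of $n_0$. So $\|g_n-\mathrm{id}\|_{C^3}=O(1/n)$. If $n_0$ is large, then also $\|g_n-\mathrm{id}\|_{C^1}$ is at most an absolute constant times $\eta$, for every $n\ge1$.

Define $p_1$ by replacing each $g_n(\xi)$ with $g_n(\xi)+\chi(|\xi|)(\xi-g_n(\xi))$. For $\xi\in\D$ and $n\ge1$, we now have
\begin{equation}\label{p1}
p_1(\Xi_n(\xi))=\Xi_{n-1}(\xi)\quad\text{and}\quad p_1(\Xi_0(\xi))=-\lambda r_0\xi.
\end{equation}

\subsection{Inserting the wandering discs}

Let $N_k=2^k$, where $k\ge k_0$ and $k_0$ is large. The maps $\xi\mapsto-\Xi_{N_{k+1}}(\xi)/(\lambda r_0)$ send $\overline\D$ into itself. By compactness, there are points $\xi_k\in\overline\D$ such that
\begin{equation}\label{xi}
-\lambda r_0\xi_k=\Xi_{N_{k+1}}(\xi_{k+1})\quad\text{for }k\ge k_0.
\end{equation}
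It follows that $|\xi_k|\sim c\,2^{-k/b}$. We can thus take $\delta_k=c_2|\xi_k|$, with $c_2>0$ so small that the discs $B(\xi_k,2\delta_k)$ are disjoint and lie in $\D_{1/4}$. Define $\tau_k$ by
\begin{equation}\label{tau}
e^{\tau_k}=\frac{\Lambda r_0\delta_k}{r_{N_{k+1}}\delta_{k+1}}.
\end{equation}
Then $1\le\tau_k\le Ck$ and $e^{\tau_k}\delta_{k+1}\to\infty$.

Let $\Phi_\tau$ be the flow of $\dot y=-\chi(|y|)y$ on $\C$. It preserves rays from the origin, equals $e^{-\tau}y$ on $\overline\D$ for $\tau\ge0$, and is the identity outside $\D_2$. We define $p$ by
\[ p\bigl(\Xi_n(\xi_k+\delta_ky)\bigr)=\Xi_{n-1}\bigl(\xi_k+\delta_k\Phi_{\tau_k/N_{k-1}}(y)\bigr) \]
for $k\ge k_0$, $N_{k-1}<n\le N_k$ and $|y|\le2$, and by $p=p_1$ elsewhere.

We check the regularity first. Each of $p_1-p_0$ and $p-p_1$ is a sum of smooth functions supported in disjoint discs. Up to a bounded factor, each term has the form $\varrho\,w((z-z^*)/\varrho)$ with $w$ supported in $\overline{\D_2}$, and so has $C^{2,\alpha}$ norm $O(\varrho^{-1-\alpha}\|w\|_{C^3})$. For the $n$th term of either sum,
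\[ \varrho\ge cn^{-1/2-2/b}\quad\text{and}\quad\|w\|_{C^3}=O(n^{-1}\log n). \]
By \eqref{b} these norms tend to zero. Since the discs are disjoint, both sums converge in $C^{2,\alpha}$. If $k_0$ is large, then $K(p)=1+O(\eta)$, which is less than $K$ for small $\eta$. The derivative $p_z$ vanishes only at $\frac12$, and $p(z)=\lambda z(1-z)$ near $\frac12$ and near infinity. Hence $\mu_p\in C^{1,\alpha}$, and $p$ is of polynomial type and degree two.

Now put $Z_k(y)=\Xi_{N_k}(\xi_k+\delta_ky)$. By \eqref{p1}, \eqref{xi}, \eqref{tau} and the disjointness of the discs $B(\xi_k,2\delta_k)$, there are unimodular constants $\omega_k$ such that
\begin{equation}\label{return}
p^{N_k+1}(Z_k(y))=Z_{k+1}\bigl(\omega_ke^{\tau_k}\Phi_{\tau_k}(y)\bigr)\quad\text{for }|y|\le2.
\end{equation}
In particular, $Z_k(\D)$ is mapped onto $Z_{k+1}(\D)$. All the forward images of $U_0=Z_{k_0}(\D)$ are round discs on which $p$ is complex affine. They lie in a bounded set and their radii tend to zero, so they are contained in $F(p)$.

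It remains to show that their boundaries do not meet $F(p)$. By forward invariance of $F(p)$, it is enough to consider a point of some $\partial Z_l(\D)$. Let $W$ be any neighbourhood of this point. For real $y>1$, the quantity $e^\tau\Phi_\tau(y)$ is non-decreasing in $\tau$, and
\[ e^{\tau_k}\Phi_{\tau_k}(y)\ge e\,\Phi_1(y)>y. \]
So under the returns \eqref{return}, every radius greater than $1$ eventually exceeds $2$. Consequently, for all large $k$, some forward image of $W$ contains the image under $Z_k$ of a radial segment from $|y|=1$ to $|y|=2$. One return later, it contains the image under $Z_{k+1}$ of a radial segment from $|y|=1$ to $|y|=2e^{\tau_k}$. As $e^{\tau_k}\delta_{k+1}\to\infty$, this includes a point $\Xi_{N_{k+1}}(\xi)$ with $|\xi|=\frac12$. After $N_{k+1}$ further steps this point arrives at $\Xi_0(\xi)$, while the inner end of the segment arrives in $\Xi_0(\D_{1/4})$. These two points lie in $B(1,r_0)$ and are at least $r_0/4$ apart, however small $W$ is. Hence the iterates are not equicontinuous at the given boundary point.

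The discs $U_n=p^n(U_0)$ are therefore components of $F(p)$. Since their radii tend to zero, the sequence is not eventually periodic, and so they are wandering domains. This proves Theorem~\ref{thm:sharp}.

\begin{rem}
In this example $\mu_p$ vanishes on every $\overline{U_n}$. Thus $C^{1,1}$ cannot be replaced by $C^{1,\alpha}$, for any $\alpha<1$, in Theorem~\ref{thm:main} or in the first statement of Corollary~\ref{cor}. We have not arranged that $\mu_p$ vanishes on the whole complement of $F(p)$, and we do not know the optimal smoothness under that stronger hypothesis.
\end{rem}

\end{document}
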